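\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}_0}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\Hess}{\operatorname{Hess}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title{Splitting theorems for eternal Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two theorems of Cheeger--Gromoll type for eternal Ricci flows, in all dimensions and with no assumption on the sign of the curvature or on collapsing. First, an eternal flow of bounded curvature containing an $\LL$-line which loses no energy is a steady gradient soliton. This contains Hamilton's theorem on eternal solutions. Second, an eternal flow is either connected at infinity or a static Ricci-flat cylinder. In particular, every Type II singularity model has exactly one end.
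\end{abstract}

\tableofcontents

\section{Introduction}

An eternal Ricci flow $(M^n,g(t))_{t\in\R}$ is a family of complete metrics on a connected manifold which solves
\begin{align}\label{E101}
\partial_t g=-2Rc
\end{align}
for all real $t$. All Ricci flows in this paper are complete and have bounded curvature on compact time intervals. We say that a flow has \emph{bounded curvature} if a single bound holds for all times. The basic examples are generated by steady gradient solitons. On such a flow there is a smooth function $u$ with
\begin{align}\label{E102}
Rc=\Hess u \quad\text{and}\quad 2\partial_t u+|\na u|^2=R.
\end{align}

Eternal flows and Ricci shrinkers are the two kinds of models in Hamilton's analysis of finite-time singularities. A Type I singularity is modeled on a shrinker (cf.~\cite{EMT11}). A Type II singularity has a blow-up limit which is a non-flat eternal flow of bounded curvature (cf.~\cite{Ha95a}\cite{Pe02}). On the side of shrinkers, the heat kernel theory of Bamler \cite{Bam20a}\cite{Bam20c} and of Li--Wang \cite{LW20}\cite{LW23} recovers much of the geometry of nonnegative Ricci curvature from \eqref{E101} alone.

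The classical rigidity theorems for eternal flows need further hypotheses. Hamilton \cite{Ha93b} proved that a simply connected eternal flow with bounded positive curvature operator is a steady gradient soliton if its scalar curvature attains its supremum. Cao \cite{Cao97} and Brendle \cite{Br09} obtained analogues under other positivity conditions, again by means of a matrix Harnack inequality. For a flow already known to be a steady gradient soliton, Munteanu--Wang \cite{MW11} proved that it is connected at infinity or splits.

The purpose of this paper is to find the Cheeger--Gromoll theorem \cite{CG71} for general eternal flows. It has two parts, one about lines and one about ends.

Lines are taken in spacetime. Following Lott \cite{Lo09}, the $\LL$-length of a curve $\gamma:[a,b]\to M$ is
\begin{align}\label{E103}
\LL(\gamma):=\frac12\int_a^b E(t)\,dt, \qquad E(t):=|\dot\gamma(t)|^2_{g(t)}+R(\gamma(t),t).
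\end{align}
This is what Perelman's $\mathcal L$-length becomes under a blow-up away from its base time. We call $E$ the \emph{energy} of $\gamma$. A \emph{line} is a curve $\gamma:\R\to M$ of bounded energy which minimizes $\LL$, with fixed endpoints, on every compact interval.

\begin{thm}[\textbf{Splitting along a line}]\label{thm:101}
Let $(M^n,g(t))_{t\in\R}$ be an eternal Ricci flow of bounded curvature which contains a line $\gamma$. Then the following properties hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The limits $E_\pm:=\lim_{t\to\pm\infty}E(t)$ exist, and $E_+\le E_-$.
\item $E_+=E_-$ if and only if there is a smooth function $u$ on $M\times\R$ satisfying \eqref{E102} and $\dot\gamma=\na u$. In this case the flow is generated by a steady gradient soliton.
\end{enumerate}
\end{thm}

Every steady gradient soliton has such a line through each point (cf.~Remark \ref{rem:501}), so Theorem \ref{thm:101} characterizes these solitons among eternal flows. For a static Ricci-flat metric and a unit speed line, it gives $\Hess u=0$ and $|\na u|=1$, which is the classical splitting.

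The proof compares two Busemann functions, as in \cite{CG71}, \cite{EH84} and the Lorentzian splitting theorem \cite{Es88}. The new feature is that the heat operator of each Busemann function is bounded by a nonzero constant. We identify these constants as $-E_\pm/2$, and show that they do not depend on the point (cf.~Proposition \ref{prop:502}).

Along an $\LL$-geodesic, $E'$ is the quantity in Hamilton's trace Harnack inequality
\begin{align}\label{E104}
\partial_tR+2\la\na R,V\ra+2Rc(V,V)\ge0 \quad\text{for all vectors } V.
\end{align}
For eternal flows, \eqref{E104} holds if the curvature operator is nonnegative \cite{Ha93a}, if the flow is K\"ahler with nonnegative bisectional curvature \cite{Cao92}, or if $M\times\R^2$ has nonnegative isotropic curvature \cite{Br09}. By \cite{Ch09}, it always holds when $n\le3$. We thus recover the theorems of Hamilton, Cao and Brendle from the trace inequality alone, without strict positivity or simple connectedness.

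\begin{cor}\label{cor:101}
Let $(M^n,g(t))_{t\in\R}$ be an eternal Ricci flow of bounded curvature satisfying \eqref{E104}. It is generated by a steady gradient soliton if and only if it contains a line. This is the case whenever $R$ attains its supremum over $M\times\R$.
\end{cor}

On a finite geodesic, no condition on the loss of energy is needed. The flow near a minimizing geodesic is almost a steady soliton, except during a set of times whose measure does not depend on the length of the geodesic.

\begin{thm}[\textbf{Almost splitting}]\label{thm:102}
For any $\Lambda\ge1$ and $\ep>0$, there is a constant $C=C(n,\Lambda,\ep)$ with the following property.

Let $(M^n,g(t))_{t\in[a,b]}$ be a Ricci flow with $|Rm|\le1$, and let $\gamma:[a,b]\to M$ minimize $\LL$. Suppose that $|\dot\gamma|\le\Lambda$ and $\operatorname{inj}_{g(t)}(\gamma(t))\ge\Lambda^{-1}$ for all $t$. Then for every $t\in[a,b]$ outside a set of measure at most $C$, there is a smooth function $u$ on $B_t(\gamma(t),\ep^{-1})$ such that
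\begin{align*}
|Rc-\Hess u|\le\ep \quad\text{and}\quad |\na u(\gamma(t))-\dot\gamma(t)|\le\ep.
\end{align*}
\end{thm}

Next we turn to ends. Eternal flows have $R\ge0$ by \cite{Ch09}, and this is all that we need from the past.

\begin{thm}[\textbf{Connectedness at infinity}]\label{thm:103}
Let $(M^n,g(t))$ be an eternal Ricci flow, or more generally a Ricci flow on $[0,\infty)$ with $R(\cdot,0)\ge0$. Then the following properties hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $M$ has more than one end, then the flow is a static product $\R\times N^{n-1}$, where $N$ is closed and Ricci-flat.
\item If the flow is not Ricci-flat, then every closed, connected, embedded, two-sided hypersurface bounds a compact domain. In particular, $H^1_c(M;\mathbb Z)=0$.
\end{enumerate}
\end{thm}

The shrinking cylinder shows that ``eternal'' cannot be weakened to ``ancient''. Hyperbolic manifolds with two cusps show that $R\ge0$ cannot be dropped. Theorem \ref{thm:103} follows from an explicit bound on the existence time (cf.~Theorem \ref{thm:301}), by which every essential neck forces a singularity. Results of this kind were known for warped products \cite{Si00}, and in dimension three by means of minimal spheres \cite{BW10}. Our proof is short and uses only the maximum principle. It plays the gradient estimate for heat solutions against the bound $\int R\,dv\le n/(2\tau)$ for conjugate heat kernel measures, two of the basic estimates in \cite{Bam20a} and \cite[Section 3]{LW23}.

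As an application, we obtain the following information on Type II singularity models (cf.~Definition \ref{def:601}).

\begin{thm}\label{thm:104}
Consider a Ricci flow on a closed manifold which develops a Type II singularity in finite time.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every Type II model $M_\infty$ has exactly one end, and $H_c^1(M_\infty;\mathbb Z)=0$.
\item Some Type II model is a steady gradient soliton if and only if some Type II model contains a line $\gamma$ with $\limsup_{|t|\to\infty}|Rm|(\gamma(t),t)>0$.
\end{enumerate}
\end{thm}

These results fall short of deciding whether every Type II singularity has a steady soliton model. Theorem \ref{thm:104} reduces that question to the existence of a line, which we do not prove. We also do not know whether $E_+<E_-$ can occur in Theorem \ref{thm:101}.

The rest of the paper is arranged as follows. Section 2 collects the maximum principle and basic facts about heat solutions. Section 3 contains the bound on the existence time and the proof of Theorem \ref{thm:103}. In Section 4, we derive a Riccati inequality along minimizing $\LL$-geodesics. Theorem \ref{thm:101} and Corollary \ref{cor:101} are proved in Section 5, and Theorems \ref{thm:102} and \ref{thm:104} in Section 6.

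\section{Preliminaries}

Throughout, $n\ge2$ and $\square:=\partial_t-\Delta$. For any smooth function $u$ on a Ricci flow, we have
\begin{align}
\square R&=2|Rc|^2\ge\tfrac2nR^2,\label{E201a}\\
\square|\na u|^2&=2\la\na\square u,\na u\ra-2|\Hess u|^2,\label{E201b}\\
\square\partial_tu&=\partial_t\square u+2\la Rc,\Hess u\ra.\label{E201c}
\end{align}

On each compact time interval $[a,b]$, there is a smooth proper function $\rho:M\to[1,\infty)$ such that
\begin{align}\label{E202}
|\na\rho|+|\Delta\rho|\le C_0 \quad\text{on } M\times[a,b];
\end{align}
see \cite[Chapter 12]{CCG2}. Considering $u-\ep\big(\rho+(C_0+1)(t-a)\big)$ and letting $\ep\searrow0$, one obtains the usual maximum principle.

\begin{lem}[Maximum principle]\label{lem:201}
Let $u$ be continuous and bounded above on $M\times[a,b]$, and smooth with $\square u\le0$ for $t>a$. Then $u\le\sup_Mu(\cdot,a)$.
\end{lem}

We will use heat solutions which are locally constant near infinity at the initial time.

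\begin{lem}\label{lem:202}
Let $(M^n,g(t))_{t\in[0,T]}$ be a Ricci flow, and let $v_0:M\to[0,1]$ be a smooth function whose gradient has compact support. Then there is a smooth $v:M\times[0,T]\to[0,1]$ with $\square v=0$ and $v(\cdot,0)=v_0$. Moreover, $|\na v|$ is bounded and $v-v_0\to0$ at spatial infinity.
\end{lem}

\begin{proof}
We obtain $v$ as a limit of solutions on a smooth exhaustion of $M$, with initial and boundary values $v_0$. The function $\square(v-v_0)=\Delta v_0$ has compact support, and by \eqref{E202},
\begin{align*}
\square e^{Bt-\rho}\ge(B-C_0-C_0^2)\,e^{Bt-\rho}.
\end{align*}
Hence Lemma \ref{lem:201} gives $|v-v_0|\le Be^{Bt-\rho}$ if $B$ is large.

Next, set $\phi=\eta(\rho/k)$, where $\eta$ is a cutoff function which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. By \eqref{E201b}, \eqref{E202} and the Cauchy--Schwarz inequality,
\begin{align*}
\square(\phi^2|\na v|^2)\le\big(\square\phi^2+8|\na\phi|^2\big)|\na v|^2\le2|\na v|^2=-\square v^2
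\end{align*}
for large $k$. Therefore $\phi^2|\na v|^2\le1+\sup|\na v_0|^2$, and we let $k\to\infty$.
\end{proof}

Finally, we recall the dichotomy for the scalar curvature.

\begin{lem}\label{lem:203}
Let $(M^n,g(t))$ be an eternal Ricci flow, or a Ricci flow on $[0,\infty)$ with $R(\cdot,0)\ge0$. Then $R\ge0$. Moreover, either the flow is static and Ricci-flat, or $R>0$ for all $t>0$.
\end{lem}

\begin{proof}
We have $R\ge0$ by \cite{Ch09} in the first case and by Lemma \ref{lem:201} in the second. If $R(x_0,t_0)=0$ with $t_0>0$, then the strong maximum principle and \eqref{E201a} give $Rc\equiv0$ for $t\le t_0$. The flow remains static by the uniqueness theorem of Chen--Zhu \cite{CZ06}.
\end{proof}

\section{Heat solutions and ends}

We begin with a pointwise form of the estimate $\int R\,dv\le n/(2\tau)$. The same device is used for the semilinear heat equation by Weissler \cite{We81}.

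\begin{lem}\label{lem:301}
Let $(M^n,g(t))_{t\in[0,T]}$ be a Ricci flow with $R\ge0$. Then the function
\begin{align*}
w:=\frac{R}{1+2tR/n}
\end{align*}
satisfies $\square w\ge0$, $w(\cdot,0)=R(\cdot,0)$ and $0\le w\le n/(2t)$.
\end{lem}

\begin{proof}
Since $w$ is a concave function of $R$, it follows from \eqref{E201a} that
\begin{align*}
\square w\ge\frac{\square R-\frac2nR^2}{(1+2tR/n)^2}\ge0.
\end{align*}
The other assertions are clear.
\end{proof}

An essential neck prevents $w$ from decaying faster than $t^{-1/2}$, which is incompatible with Lemma \ref{lem:301} for large $t$. This is the mechanism of Fujita's blow-up theorem \cite{Fu66} on the real line. The lower bound for $w$ follows Ledoux's semigroup proof of isoperimetric inequalities \cite{Le94}. Heat solutions were earlier used to detect one-dimensional cohomology under the Ricci flow by Ilmanen--Knopf \cite{IK03}.

\begin{thm}[\textbf{Bound on the existence time}]\label{thm:301}
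Let $(M^n,g(t))_{t\in[0,T]}$ be a Ricci flow with $R(\cdot,0)\ge0$. Let $\Omega\subset M$ be an open set with compact smooth boundary $\Sigma$, such that neither $\Omega$ nor $M\setminus\Omega$ has compact closure. Suppose that, at time $0$, we have $R\ge\kappa>0$ on the $r$-neighborhood of $\Sigma$. Then
\begin{align}\label{E301}
T\le\max\left\{\frac n\kappa,\ \frac{32n^2}{\kappa^2r^2}\right\}.
\end{align}
\end{thm}

\begin{proof}
Let $U$ be the $r$-neighborhood of $\Sigma$. Smoothing a function of the signed distance to $\Sigma$, we find a smooth $v_0:M\to[0,1]$ with $|\na v_0|\le r^{-1}$, which equals $1$ on $\Omega\setminus U$ and $0$ on $M\setminus(\Omega\cup U)$. Let $v$ and $w$ be given by Lemma \ref{lem:202} and Lemma \ref{lem:301}. At time $0$,
\begin{align}\label{E302}
\kappa r|\na v|\le w \quad\text{and}\quad \kappa\,v(1-v)\le\frac w4.
\end{align}

By \eqref{E201b}, we have $\square\sqrt{|\na v|^2+\ep^2}\le0$ for every $\ep>0$. Thus Lemma \ref{lem:201} shows that the first inequality in \eqref{E302} is preserved:
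\begin{align}\label{E303}
\kappa r|\na v|\le w \quad\text{on } M\times[0,T].
\end{align}
Since $\square\big(v(1-v)\big)=2|\na v|^2$, the function $2t|\na v|^2-v(1-v)$ is also a bounded subsolution. It is nonpositive at time $0$, so
\begin{align}\label{E304}
|\na v|\le\frac1{\sqrt{8t}}.
\end{align}
Combining \eqref{E303} and \eqref{E304}, we obtain for $t>0$ that
\begin{align*}
\square\left(\kappa\,v(1-v)-\Big(\frac14+\frac{\sqrt{2t}}r\Big)w\right)\le2\kappa|\na v|^2-\frac w{r\sqrt{2t}}\le0.
\end{align*}
It follows from \eqref{E302}, Lemma \ref{lem:201} and Lemma \ref{lem:301} that
\begin{align}\label{E305}
\kappa\,v(1-v)\le\Big(\frac14+\frac{\sqrt{2t}}r\Big)\frac n{2t}.
\end{align}

By Lemma \ref{lem:202}, $v(\cdot,T)$ tends to $1$ at infinity in $\Omega$ and to $0$ at infinity in $M\setminus\Omega$. Since $M$ is connected, $v(\cdot,T)$ takes the value $1/2$. At such a point, \eqref{E305} becomes
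\begin{align*}
1\le\frac n{2\kappa T}+\frac{2\sqrt2\,n}{\kappa r\sqrt T}.
\end{align*}
One of the two terms is at least $1/2$, which gives \eqref{E301}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:103}]
Suppose the flow is not Ricci-flat. By Lemma \ref{lem:203}, $R(\cdot,1)$ has a positive lower bound on every compact set. Applying Theorem \ref{thm:301} from time $1$, with $T$ arbitrarily large, we see that no compact hypersurface divides $M$ into two noncompact parts. The same holds for every connected covering of $M$, with the lifted flow. In particular, $M$ has at most one end.

Let $\Sigma$ be as in (ii). If $\Sigma$ did not separate $M$, then a lift of $\Sigma$ would divide the associated infinite cyclic covering into two noncompact parts. So $\Sigma$ separates $M$, and one of its sides is compact. Every class in $H_c^1(M;\mathbb Z)$ is dual to a closed co-oriented hypersurface, and (ii) follows.

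Consequently, if $M$ has more than one end, the flow is static and Ricci-flat. Then (i) is the Cheeger--Gromoll theorem.
\end{proof}

\section{$\LL$-geodesics and the Riccati inequality}

For spacetime points $p=(x,s)$ and $q=(y,t)$ with $s<t$, let $L(p,q)$ be the infimum of $\LL$ over curves from $p$ to $q$. For a curve $\sigma$, we write $\sigma_t:=(\sigma(t),t)$.

On a compact time interval, the metrics are complete and uniformly equivalent, and $R$ is bounded. Hence minimizers exist and are smooth, and $L$ is continuous. Moreover, $L(p,q)\le L(p,z)+L(z,q)$ for any point $z$ at an intermediate time. The velocity $X=\dot\sigma$ of a minimizer satisfies the $\LL$-geodesic equation
\begin{align}\label{E401}
\na_XX=2Rc(X)+\tfrac12\na R.
\end{align}
Therefore its energy satisfies
\begin{align}\label{E402}
E'=\partial_tR+2\la\na R,X\ra+2Rc(X,X).
\end{align}
On an eternal flow of bounded curvature, we have $R\ge0$, and all derivatives of the curvature are bounded by Shi's estimates. In this case, \eqref{E402} gives
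\begin{align}\label{E403}
|E'|\le C(1+E),
\end{align}
where $C$ depends only on the flow.

The Hamilton--Jacobi equation of $\LL$ is
\begin{align}\label{E404}
2\partial_tu+|\na u|^2=R.
\end{align}
The next identity is a pointwise version of the computation behind the entropy convexity in \cite{Lo09}; see also \cite[Section 7]{Pe02}.

\begin{lem}\label{lem:401}
Let $u$ be a smooth solution of \eqref{E404} on an open subset of the spacetime. Then
\begin{align}
\partial_t\square u+\la\na\square u,\na u\ra&=|\Hess u-Rc|^2,\label{E405a}\\
\Delta u-R&=-\square u-\tfrac12\big(|\na u|^2+R\big).\label{E405b}
\end{align}
Moreover, along any curve $\sigma$ with energy $E$,
\begin{align}\label{E405c}
\frac12E-\frac d{dt}u(\sigma_t)=\frac12|\dot\sigma-\na u|^2.
\end{align}
\end{lem}

\begin{proof}
We apply $\square$ to \eqref{E404}. By \eqref{E201a}--\eqref{E201c},
\begin{align*}
2\partial_t\square u+4\la Rc,\Hess u\ra+2\la\na\square u,\na u\ra-2|\Hess u|^2=2|Rc|^2,
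\end{align*}
which is \eqref{E405a}. The other two identities follow by substituting $\partial_tu=\frac12(R-|\na u|^2)$.
\end{proof}

Since $L$ need not be smooth, we work with support functions.

\begin{lem}\label{lem:402}
Let $[a,b]$ lie in the interior of the time interval of a Ricci flow, let $\sigma:[a,b]\to M$ minimize $\LL$, and let $c\in(a,b)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Near $\{\sigma_t\mid c<t\le b\}$ there is a smooth solution $u$ of \eqref{E404} such that $u\ge L(\sigma_a,\cdot)$, with equality along $\sigma$.
\item Near $\{\sigma_t\mid a\le t<c\}$ there is a smooth solution $u$ of \eqref{E404} such that $u\le-L(\cdot,\sigma_b)$, with equality along $\sigma$.
\end{enumerate}
In both cases, $P(t):=\square u(\sigma_t)$ is determined by $c$ and the geodesic $\sigma$, independently of $a$ and $b$, and satisfies
\begin{align}\label{E406}
P'\ge\frac1n\Big(P+\frac E2\Big)^2.
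\end{align}
\end{lem}

\begin{proof}
We first recall why no time $t\in[a,b]\setminus\{c\}$ is conjugate to $c$. Let $J$ be a Jacobi field vanishing at $c$ and $t$. We restrict it to the interval between these times and extend it by zero to $[a,b]$. The second variation of $\LL$ is nonnegative and vanishes on this field. Hence the extended field solves the Jacobi equation weakly, and therefore smoothly, on $[a,b]$. It vanishes on one side of $c$, so $J=0$.

Let $\sigma^V$ be the solution of \eqref{E401} with $\sigma^V(c)=\sigma(c)$ and $\dot\sigma^V(c)=V$. By the above, the time-preserving map $(V,t)\mapsto\sigma^V_t$ is a diffeomorphism near $\{\dot\sigma(c)\}\times([a,b]\setminus\{c\})$. We define
\begin{align*}
u(\sigma^V_t):=A+\frac12\int_c^t\big(|\dot\sigma^V|^2+R\big)\,ds,
\end{align*}
where $A=\LL(\sigma|_{[a,c]})$ in case (i) and $A=-\LL(\sigma|_{[c,b]})$ in case (ii).

In case (i), $u(q)$ is the length of a broken curve from $\sigma_a$ to $q$. In case (ii), $-u(q)$ is the length of a broken curve from $q$ to $\sigma_b$. This proves the inequalities, and equality holds along $\sigma$ because $\sigma$ is minimizing.

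The first variation formula gives $\na u=\dot\sigma^V$. Differentiating the definition of $u$ in $t$ then yields \eqref{E404}. Finally, \eqref{E406} follows from \eqref{E405a}, \eqref{E405b} and $|\Hess u-Rc|^2\ge(\Delta u-R)^2/n$.
\end{proof}

Notice that no curvature term appears in \eqref{E406}. We record its elementary consequences.

\begin{lem}\label{lem:403}
Let $P\in C^1([\alpha,\beta])$ satisfy \eqref{E406} for a continuous function $E\ge0$. Then $P$ is nondecreasing, and the following properties hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $P(t)\le\dfrac n{\beta-t}$. If $E\le\Lambda$, then also $P(t)\ge-\dfrac\Lambda2-\dfrac n{t-\alpha}$.
\item For $\alpha\le s<t\le\beta$,
\begin{align*}
\frac12\int_s^tE\le-(t-s)P(s)+\sqrt{n(t-s)\big(P(t)-P(s)\big)}.
\end{align*}
\item For any Lipschitz function $\varphi$ with $\varphi(\alpha)=0$,
\begin{align*}
\varphi(\beta)^2P(\beta)\ge-\int_\alpha^\beta\big(n\dot\varphi^2+E\varphi\dot\varphi\big).
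\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $P(t)>0$, then $(-1/P)'\ge1/n$ on $[t,\beta]$, so $1/P(t)\ge(\beta-t)/n$. If $E\le\Lambda$ and $Q:=P+\Lambda/2$ is negative at $t$, then $(-1/Q)'\ge1/n$ on $[\alpha,t]$, so $-1/Q(t)\ge(t-\alpha)/n$.

(b) On $[s,t]$ we have $E/2+P(s)\le E/2+P\le\sqrt{nP'}$. We integrate and use the Cauchy--Schwarz inequality.

(c) We integrate the inequality
\begin{align*}
(\varphi^2P)'&\ge\frac{\varphi^2}n\Big(P+\frac E2\Big)^2+2\varphi\dot\varphi\Big(P+\frac E2\Big)-E\varphi\dot\varphi\ge-n\dot\varphi^2-E\varphi\dot\varphi. \qedhere
\end{align*}
\end{proof}

\section{Busemann functions and the splitting theorem}

In this section, $(M^n,g(t))_{t\in\R}$ is an eternal Ricci flow of bounded curvature. Until the end of the proof of Theorem \ref{thm:101}, we fix a line $\gamma$ with energy $E$. We first prove Theorem \ref{thm:101}(i).

\begin{prop}\label{prop:501}
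The limits $E_\pm$ exist, and $E_+\le E_-$.
\end{prop}

\begin{proof}
Lemma \ref{lem:402}, with $c=0$ and $[a,b]$ arbitrarily large, gives a solution $P$ of \eqref{E406} on $\R\setminus\{0\}$. By Lemma \ref{lem:403}(a), we have $P\le0$ on $(0,\infty)$ and $P\ge-\frac12\sup E$ on $(-\infty,0)$. Since $P$ is nondecreasing on both intervals, it has finite limits $P_\pm$ at $\pm\infty$. It follows from \eqref{E406} that
\begin{align*}
\int_t^{t+1}\Big(P_\pm+\frac E2\Big)^2\longrightarrow0 \quad\text{as } t\to\pm\infty.
\end{align*}
As $E$ is bounded, it is uniformly Lipschitz by \eqref{E403}. Hence $E(t)\to-2P_\pm$.

Next, for $k>0$ we take $c<-k$ in Lemma \ref{lem:402}, and apply Lemma \ref{lem:403}(c) on $[-k,k]$ with $\varphi=1-|t|/k$. This gives
\begin{align*}
0\le\frac{2n}k+\int_{-k}^kE\varphi\dot\varphi.
\end{align*}
The right side tends to $(E_--E_+)/2$ as $k\to\infty$.
\end{proof}

For $T>0$, we define on $M\times(-T,T)$ the approximate Busemann functions
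\begin{align*}
u_T^-(q):=L(\gamma_{-T},q)-L(\gamma_{-T},\gamma_0),\qquad u_T^+(q):=L(\gamma_0,\gamma_T)-L(q,\gamma_T).
\end{align*}
By the triangle inequality and the minimality of $\gamma$, we have for $T<T'$ and $|t|<T$ that
\begin{align}
&u_T^+\le u_{T'}^+\le u_{T'}^-\le u_T^-,\label{E501a}\\
&u_T^\pm(\gamma_t)=\frac12\int_0^tE.\label{E501b}
\end{align}
Hence the functions $u_T^\pm$ are uniformly bounded on compact sets, and converge monotonically to functions $u^+\le u^-$ on $M\times\R$.

As usual, $\square h\ge c$ holds at $q$ \emph{in the barrier sense} if there is a smooth function $\tilde h\ge h$ near $q$ with $\tilde h(q)=h(q)$ and $\square\tilde h(q)\ge c$. The opposite inequality is defined with $\tilde h\le h$. The following estimate is the main step of the proof.

\begin{prop}\label{prop:502}
Let $K\subset M\times\R$ be compact and $\ep>0$. If $T$ is sufficiently large, then
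\begin{align}\label{E502}
\square u_T^-\ge-\frac{E_-}2-\ep \quad\text{and}\quad \square u_T^+\le-\frac{E_+}2+\ep
\end{align}
at every point of $K$, in the barrier sense.
\end{prop}

\begin{proof}
Fix $q=(x,t)\in K$. In the proof, the constants $C$ and all error terms as $T\to\infty$ are uniform in $q\in K$.

\emph{The first inequality.} Let $\sigma$ be a minimizer from $\gamma_{-T}$ to $q$, with energy $E_\sigma\ge0$. Since $u_T^-(q)$ is bounded,
\begin{align}\label{E503}
\int_{-T}^tE_\sigma=2u_T^-(q)+\int_{-T}^0E=E_-T+o(T).
\end{align}
Let $P$ be given by Lemma \ref{lem:402}(i) for $\sigma$, with $c=-T+\frac12$. It suffices to bound $P(t)$ from below. Set $\alpha=-T+1$ and $\ell=t-\alpha$. For $\delta>0$, we define
\begin{align*}
\varphi(s):=\frac1{\lambda}\left(\sqrt{\frac{s-\alpha}\ell+\delta}-\sqrt\delta\right),\qquad \lambda:=\sqrt{1+\delta}-\sqrt\delta.
\end{align*}
Then $\varphi(\alpha)=0$, $\varphi(t)=1$, and
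\begin{align*}
0\le\varphi\dot\varphi\le\frac1{2\lambda^2\ell},\qquad \int_\alpha^t\dot\varphi^2\le\frac1{4\lambda^2\delta\ell}.
\end{align*}
Lemma \ref{lem:403}(c) and \eqref{E503} yield
\begin{align*}
P(t)\ge-\frac n{4\lambda^2\delta\ell}-\frac1{2\lambda^2\ell}\int_{-T}^tE_\sigma=-\frac{E_-}{2\lambda^2}+o(1).
\end{align*}
Since $\lambda\to1$ as $\delta\to0$, the first inequality follows by choosing first $\delta$ small and then $T$ large.

\emph{The second inequality.} Let $\sigma$ now be a minimizer from $q$ to $\gamma_T$. As before,
\begin{align}\label{E504}
\int_t^TE_\sigma=E_+T+o(T).
\end{align}
Let $P$ be given by Lemma \ref{lem:402}(ii) for $\sigma$, with $c=T-\frac12$. We have to bound $P(t)$ from above, so we may assume $P(t)\ge-E_+/2$. Applying Lemma \ref{lem:403}(a) on $[t,T-1]$, we then have
\begin{align}\label{E505}
-\frac{E_+}2\le P\le n \quad\text{on } [t,T-2].
\end{align}

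Here we must exclude that the integral in \eqref{E504} concentrates near time $T$. By \eqref{E505} and Lemma \ref{lem:403}(b), we have $\int_{T-3}^{T-2}E_\sigma\le C$. Then \eqref{E403} gives $E_\sigma\le C$ on all of $[T-3,T]$. Thus \eqref{E504} remains true for the integral over $[t,T-2]$. Applying Lemma \ref{lem:403}(b) on this interval and using \eqref{E505}, we obtain
\begin{align*}
\frac{E_+}2T+o(T)\le-(T-2-t)P(t)+C\sqrt T.
\end{align*}
Therefore $P(t)\le-E_+/2+o(1)$, as required.
\end{proof}

Now we can prove the rigidity statement.

\begin{proof}[Proof of Theorem \ref{thm:101}(ii)]
Suppose first that $u$ satisfies \eqref{E102} and $\dot\gamma=\na u$. By \eqref{E405a}, $\square u$ is constant along $\gamma$. By \eqref{E405b}, it equals $-E/2$ there. Hence $E$ is constant.

Conversely, suppose $E_+=E_-=:E_0$. We proceed in four steps.

\medskip
\emph{Step 1: $u^-=u^+$ almost everywhere.} The excess $e_T:=u_T^--u_T^+$ is nonnegative and vanishes along $\gamma$. Fix $a\in\R$ and a bounded connected smooth domain $\Omega$ containing $\gamma(a+1)$. Given $\ep>0$, Proposition \ref{prop:502} shows that for large $T$,
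\begin{align*}
\square\big(e_T+3\ep(t-a)\big)>0 \quad\text{on } \overline\Omega\times[a,a+1]
\end{align*}
in the barrier sense.

Let $\chi\in C_c(\Omega)$ with $0\le\chi\le1$, and let $h$ solve $\square h=0$ on $\Omega\times(a,a+1]$, with zero boundary values and initial value $\chi e_T(\cdot,a)$. The function $e_T+3\ep(t-a)-h$ can attain its minimum only on the parabolic boundary, so it is nonnegative. Evaluating it at $\gamma_{a+1}$ and using $u^--u^+\le e_T$, we find
\begin{align*}
\int_\Omega H_\Omega(\gamma_{a+1};y,a)\,\chi(y)\,(u^--u^+)(y,a)\,dV_a(y)\le3\ep,
\end{align*}
where $H_\Omega>0$ is the Dirichlet heat kernel. Since $\ep$, $\chi$, $\Omega$ and $a$ are arbitrary, the assertion follows.

\medskip
\emph{Step 2: $u^-$ is smooth and $\square u^-=-E_0/2$.} For continuous functions, inequalities in the barrier sense also hold in the viscosity sense, and hence in the sense of distributions (cf.~\cite{Is95}). We may therefore pass to the limit in \eqref{E502} by dominated convergence. By Step 1, $\square u^-=-E_0/2$ in the sense of distributions. Thus $u^-$ agrees almost everywhere with a smooth function $u$ satisfying
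\begin{align}\label{E506}
\square u=-\frac{E_0}2.
\end{align}

As a decreasing limit of continuous functions, $u^-$ is upper semicontinuous, so $u^-\ge u$ everywhere. On the other hand, the triangle inequality gives $u^-(q)\le u^-(p)+L(p,q)$. Given $q=(x,t)$, we choose points $p_j=(x_j,t_j)$ with $t_j\nearrow t$, $d_t(x_j,x)<t-t_j$ and $u^-(p_j)=u(p_j)$. Then $L(p_j,q)\to0$, and hence $u^-(q)\le u(q)$. Therefore $u^-=u$. By Dini's theorem, $u_T^-\to u$ locally uniformly.

\medskip
\emph{Step 3: $u$ solves \eqref{E404}.} Fix $q$, and let $\zeta\ge0$ be a smooth function on a compact neighborhood of $q$ which vanishes only at $q$. For large $T$, the function $u_T^--u+\zeta$ has an interior minimum point $q_T$, and $q_T\to q$.

By Lemma \ref{lem:402}(i), a smooth solution $\tilde u_T$ of \eqref{E404} touches $u_T^-$ from above at $q_T$. Then $\tilde u_T-u+\zeta$ also has a local minimum at $q_T$. Hence $u-\zeta$ has the same spacetime differential as $\tilde u_T$ at $q_T$, and satisfies \eqref{E404} at that point. Since $d\zeta(q)=0$, letting $T\to\infty$ proves \eqref{E404} for $u$ at $q$.

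\medskip
\emph{Step 4: conclusion.} By \eqref{E506}, the left side of \eqref{E405a} vanishes. Hence $Rc=\Hess u$, which proves \eqref{E102}. From \eqref{E501b} and \eqref{E405c}, we obtain $\dot\gamma=\na u$.

Moreover, \eqref{E405b} gives $|\na u|^2+R=E_0$, so $\partial_tu=E_0/2-|\na u|^2$. Consequently, the vector field $\na u$ satisfies
\begin{align*}
\partial_t(\na u)=2Rc(\na u)-\na|\na u|^2=0.
\end{align*}
It is bounded and therefore complete. If $\psi^t$ denotes the flow of $-\na u$, then $\partial_tg=-2\Hess u$ implies $g(t)=(\psi^t)^*g(0)$. This completes the proof.
\end{proof}

\begin{rem}\label{rem:501}
Let $(M,g,u_0)$ be a complete steady gradient soliton, with $Rc=\Hess u_0$ and $|\na u_0|^2+R=E_0$. Let $\psi^t$ be the flow of $-\na u_0$ and set $g(t)=(\psi^t)^*g$. Then $u=u_0\circ\psi^t+E_0t/2$ satisfies \eqref{E102}. For any $x\in M$, the curve $\gamma(t)=\psi^{-t}(x)$ has $\dot\gamma=\na u$, so it is a line by \eqref{E405c}. Both the energy and $|Rm|$ are constant along it.
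\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:101}]
By \eqref{E104} and \eqref{E402}, the energy is nondecreasing along every $\LL$-geodesic. Thus every line has $E_+\ge E_-$, and the first assertion follows from Theorem \ref{thm:101} and Remark \ref{rem:501}.

Suppose now that $R(x_0,t_0)=R_0:=\sup R$. Since $\partial_tR\ge0$, we have $R(x_0,t)=R_0$ for $t\ge t_0$. By Kotschwar \cite{Ko15}, on a complete flow of bounded curvature the tensor $g(x_0,t)$ is real analytic in $t$. Hence so is $R(x_0,t)=-\frac12\operatorname{tr}_g\partial_tg$, and $R(x_0,t)=R_0$ for all $t$.

A minimizer from $(x_0,s)$ to $(x_0,t)$ has energy at least $R_0$ at time $s$, and therefore on all of $[s,t]$. Its length is thus at least $R_0(t-s)/2$, which is the length of the constant curve. So the constant curve $x_0$ is a line.
\end{proof}

\section{Almost splitting and singularity models}

We will use the following consequence of Hamilton's compactness theorem \cite{Ha95b}.

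\begin{lem}\label{lem:601}
Let $(M_i^n,g_i(t))_{t\in[-m_i,m_i]}$ be Ricci flows with $m_i\to\infty$ and uniformly bounded curvature. Let $\gamma_i:[-m_i,m_i]\to M_i$ be minimizers of $\LL$ with uniformly bounded speed, and suppose that $\operatorname{inj}_{g_i(0)}(\gamma_i(0))$ has a uniform positive lower bound. Then a subsequence of the flows, pointed at $\gamma_i(0)$, converges smoothly to an eternal flow of bounded curvature, and $\gamma_i$ converges locally smoothly to a line.
\end{lem}

\begin{proof}
The flows subconverge by \cite{Ha95b}, and the curves subconverge by \eqref{E401}. The limit curve has bounded energy. Suppose that it had a strictly shorter competitor on some compact interval. We could transfer this competitor to $M_i$ and adjust its endpoints at a cost tending to zero. For large $i$, this would contradict the minimality of $\gamma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:102}]
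We may assume $b-a>4$. By Lemma \ref{lem:402}, there is a solution $P$ of \eqref{E406} on $[a+1,b-1]$. We have $|E|\le\Lambda_1=\Lambda_1(n,\Lambda)$. Applying Lemma \ref{lem:403}(a) to $P-\Lambda_1/2$ and $E+\Lambda_1$, we obtain
\begin{align*}
|P|\le C_1(n,\Lambda) \quad\text{on } [a+2,b-2].
\end{align*}

For $m\ge1$, we call a time $t$ \emph{$m$-good} if $[t-m,t+m]\subset[a+2,b-2]$ and
\begin{align}\label{E601}
P(t+m)-P(t-m)\le\frac1m.
\end{align}
Since $P$ is nondecreasing, the integral in $t$ of the left side of \eqref{E601} is at most $4C_1m$. Hence the times which are not $m$-good have measure at most $4C_1m^2+2m+4$. It remains to show that the conclusion holds at all $m$-good times, if $m=m(n,\Lambda,\ep)$ is large.

Otherwise, there is a sequence of examples for which the conclusion fails at an $m_i$-good time, with $m_i\to\infty$. We translate this time to $0$. By Lemma \ref{lem:601}, a subsequence converges to an eternal flow containing a line $\gamma_\infty$. By \eqref{E601}, we may assume that $P_i$ converges locally uniformly to a constant. Moreover, \eqref{E406} and \eqref{E601} give
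\begin{align*}
\int_{-m_i}^{m_i}\Big(P_i+\frac{E_i}2\Big)^2\le\frac n{m_i}.
\end{align*}
Thus $\gamma_\infty$ has constant energy, and Theorem \ref{thm:101} provides a function $u$ with $Rc=\Hess u$ and $\dot\gamma_\infty=\na u$. Transferring $u(\cdot,0)$ to the approximating manifolds, we obtain a contradiction for large $i$.
\end{proof}

Finally, we apply our results to singularities.

\begin{defn}\label{def:601}
Let $(M^n,g(t))_{t\in[0,T)}$ be a Ricci flow on a closed manifold, with $T<\infty$. A \textbf{Type II model} is a non-flat eternal flow of bounded curvature which is a smooth pointed limit of $(M,Q_ig(t_i+Q_i^{-1}t),x_i)$, where $t_i\to T$ and $Q_i\to\infty$.
\end{defn}

Type II models exist whenever $\sup(T-t)|Rm|=\infty$; see \cite[Section 16]{Ha95a} and \cite[Section 4]{Pe02}. By Perelman's no-local-collapsing theorem in its scalar curvature form (cf.~\cite[Section 13]{KL08}), there is a constant $\kappa>0$ such that every model satisfies
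\begin{align}\label{E602}
|B_t(x,r)|_t\ge\kappa r^n \quad\text{whenever } R\le r^{-2} \text{ on } B_t(x,r).
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:104}]
(i) Suppose first that $M_\infty$ is not Ricci-flat. Then it is noncompact, because a closed flow with $R>0$ becomes singular in finite time. The conclusion follows from Theorem \ref{thm:103}.

If $M_\infty$ is Ricci-flat, then it has Euclidean volume growth by \eqref{E602}, and so does each of its coverings. Hence no covering is compact or isometric to $\R\times N$ with $N$ closed. By the Cheeger--Gromoll theorem, every connected covering has exactly one end. As in the proof of Theorem \ref{thm:103}, this implies $H_c^1(M_\infty;\mathbb Z)=0$.

(ii) If a model is a steady gradient soliton, we apply Remark \ref{rem:501} at a point where $Rm\ne0$.

Conversely, let $\gamma$ be a line in a model, and let $s_j\to\infty$ or $s_j\to-\infty$ satisfy $|Rm|(\gamma_{s_j})\ge c>0$. By \eqref{E602} and the curvature bound, the injectivity radius of the model is bounded below. We translate $s_j$ to $0$ and apply Lemma \ref{lem:601}. The limit is a non-flat eternal flow of bounded curvature, and it is again a Type II model by a diagonal argument. By Proposition \ref{prop:501}, it contains a line of constant energy $E_+$ or $E_-$. Theorem \ref{thm:101} shows that it is a steady gradient soliton.
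\end{proof}

\end{document}
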